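\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\x}{{\bf x}}
\newcommand{\y}{{\bf y}}
\newcommand{\z}{{\bf z}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\capa}{\mathrm{cap}}
\newcommand{\EQ}{E^{\rm QM}}
\newcommand{\EO}{E^{\rm 1D}}

\begin{document}

\title{\bf Optimal Accuracy of the One-Dimensional Description of
Dilute, Trapped Bose Gases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A dilute Bose gas in a narrow trap is known to have, asymptotically,
the ground state energy of the Lieb-Liniger gas. We determine the
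accuracy of this approximation. If $r$ is the width of the trap and
$\mu$ the scale of the longitudinal energy per particle, the three- and
one-dimensional energies per particle differ by at most $Cr^2\mu^2$.
The relative error is thus of first order in the ratio of $\mu$ to the
transverse energy gap, and this order cannot be improved. The bound is
uniform in the particle number and in the longitudinal potential. It
holds for all repulsive interactions of finite range, including hard
cores, and the scattering length $a$ may be any bounded multiple of $r$.

The one-dimensional model that achieves this accuracy has the exact
scattering length of two particles in the waveguide. This justifies
Olshanii's renormalized coupling constant for the many-body ground state
energy. The result also covers the confinement-induced resonance, beyond
which the Lieb-Liniger gas is replaced by a gas of hard rods.
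\end{abstract}

\section{Introduction}

Cold atoms in a long, narrow trap can behave as a one-dimensional gas,
because exciting the transverse motion costs a large energy. Experiments
are usually analyzed with the delta-function model of Lieb and Liniger
\cite{LL} and the coupling constant that Olshanii \cite{olshanii}
derived from two-body scattering in a waveguide. That constant contains
a correction due to virtual transverse excitations. It diverges at the
confinement-induced resonance, where the scattering length $a$ is
comparable to the width $r$ of the trap. According to perturbation
theory, the same excitations generate a three-body force
\cite{mury,mazets} that limits the accuracy of the model.

The rigorous theory begins with Lieb, Seiringer and Yngvason \cite{LSY}.
They showed that the ground state energy of $N$ particles is
asymptotically given by a density functional built on the Lieb-Liniger
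energy, provided that $N\to\infty$, $a/r\to0$, and the longitudinal
energy per particle is small compared with $r^{-2}$. Seiringer and Yin
\cite{SY} compared the three- and one-dimensional Hamiltonians directly,
including their excited states. Their relative error for an eigenvalue
$E$ is of order $(Na/r)^{1/8}+N^2(Na/r)^{3/8}+r^2E$, so it is not
uniform in $N$. Both papers use the unrenormalized coupling constant, and
their errors are too large to reveal Olshanii's correction. For strictly
one-dimensional gases at low density, Agerskov, Reuvers and Solovej
\cite{ARS} proved that the first correction to the free fermion energy
depends only on the one-dimensional scattering length. They also raised
the question of obtaining positive values of that length by confinement.

Here we compare the three- and one-dimensional ground state energies with
an error of optimal order, uniformly in $N$ and for $a/r$ in any bounded
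interval. In units with $\hbar=2m=1$, the Hamiltonian is
\begin{equation}\label{ham}
H=\sum_{j=1}^N\Big(-\Delta_j+r^{-2}V^\perp(\x_j^\perp/r)+V(z_j)\Big)
+\sum_{i<j}v_a(\x_i-\x_j),\qquad v_a(\x)=a^{-2}v(|\x|/a),
\end{equation}
where $\x=(\x^\perp,z)$. The interaction $v$ takes values in
$[0,\infty]$ and has finite range $R_0$ and scattering length $1$. The
transverse potential $V^\perp$ is locally bounded and tends to $\infty$
at infinity. The longitudinal potential $V:\R\to[0,\infty]$ is any
measurable function tending to $\infty$ at infinity; a box with hard
walls is allowed. We write $\EQ$ for the infimum of the quadratic form of
\eqref{ham}. Let $e^\perp$ and $b>0$ be the lowest eigenvalue and the
normalized ground state of $-\Delta^\perp+V^\perp$, and put
$b_r=r^{-1}b(\cdot/r)$. The coupling constant of \cite{LSY,SY} is
\begin{equation}\label{defg}
g=\frac{8\pi a}{r^2}\int_{\R^2}b^4 .
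\end{equation}

Two particles in the waveguide ($V=0$) have a scattering solution at the
threshold energy $2e^\perp/r^2$. For large $|z_1-z_2|$ it behaves like
\begin{equation}\label{asym}
\big(|z_1-z_2|-\alpha\big)\,b_r(\x_1^\perp)\,b_r(\x_2^\perp).
\end{equation}
We call $\alpha$ the \emph{waveguide scattering length}; its variational
definition is \eqref{defalpha} below. For $\alpha<0$, let $\EO(\alpha)$
be the ground state energy of the Lieb-Liniger Hamiltonian
\begin{equation}\label{1d}
\sum_{j=1}^N\big(-\partial_j^2+V(z_j)\big)
+g_{\rm 1D}\sum_{i<j}\delta(z_i-z_j),\qquad g_{\rm 1D}=-4/\alpha .
\end{equation}
For $\alpha\ge0$, replace the delta interaction by the condition that the
wave function vanish whenever $|z_i-z_j|\le\alpha$. This is Girardeau's
gas of hard rods \cite{gira}, whose relevance beyond the resonance was
suggested in \cite{astra}. In both cases the one-dimensional interaction
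has scattering length $\alpha$.

The longitudinal energy scale is defined by an infimum over bounded
intervals $I$:
\begin{equation}\label{defmu}
\mu=\inf_I\left\{\frac1{|I|}\int_IV+\frac1{|I|^2}
+\frac N{|I|}\min\Big\{\frac N{|I|},g\Big\}\right\}.
\end{equation}
For boxes and power law traps, $\mu$ is comparable to $\EO(\alpha)/N$
(see Section~\ref{regions}).

\begin{thm}[From 3D to 1D with optimal error]\label{T1}
For every $\Lambda>0$ there are constants $c,C>0$, depending only on
$\Lambda$, $v$ and $V^\perp$, with the following property. For all
$N\ge2$ and all $V$, if $a\le\Lambda r$ and $r^2\mu\le c$, then
\begin{equation}\label{main}
\boxed{\quad\Big|\EQ-\frac{Ne^\perp}{r^2}-\EO(\alpha)\Big|
\le C\,N\mu\cdot r^2\mu .\quad}
\end{equation}
With the coupling constant \eqref{defg} in place of $g_{\rm 1D}$,
\begin{equation}\label{bare}
\Big|\EQ-\frac{Ne^\perp}{r^2}-\EO(-4/g)\Big|
\le C\,N\mu\Big(r^2\mu+\min\Big\{\frac ar,\,r\sqrt\mu\Big\}\Big).
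\end{equation}
\end{thm}

The only small parameter is $r^2\mu$, the ratio of the longitudinal
energy to the transverse gap. We show in Subsection~\ref{opt} that the
bound \eqref{main} is attained, up to a constant, at weak coupling. We do
not claim that it is sharp in every parameter region. We also do not
treat excited states, and our constants are not uniform as
$\Lambda\to\infty$.

Unlike \cite{LSY,SY}, we do not construct separate upper and lower
bounds. We join the three-dimensional interaction to a one-dimensional
one by a path of repulsive potentials along which $\alpha$ is
\emph{exactly constant}, and we differentiate the ground state energy.
The derivative would vanish if the wave function of a close pair were
exactly the scattering solution. The deviation is caused by the trap and
by collisions with third particles. It is estimated by means of the
two-particle heat kernel and pointwise bounds on the two- and
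three-particle densities.

Several tools are borrowed. The subsolution property of reduced densities
is due to M.~and T.~Hoffmann-Ostenhof \cite{HO}, and the use of
exponential weights to Agmon \cite{agmon} and Davies \cite{davies}. The
bound on local particle numbers uses Dyson's lemma and a counting argument
in cells, in the spirit of \cite{dyson,LY}. Replacing a potential by a
more convenient one of nearly the same scattering length is a familiar
step in lower bounds; see, e.g., \cite{FS}.

Section~\ref{regions} derives consequences of Theorem~\ref{T1} and proves
its optimality. Section~\ref{two} contains the two-particle estimates and
Section~\ref{dens} the bounds on the densities. They are combined in
Section~\ref{proof}. The Appendix concerns the size of $\alpha$.

\section{The parameter regions}\label{regions}

\subsection{The coupling constant}

The following facts are proved in the Appendix. Part (b) is Olshanii's
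formula \cite{olshanii}, which he derived for a pseudopotential.

\begin{prop}\label{Palpha}
{\rm(a)} For $a\le\Lambda r$ we have $\alpha\le R_0a$ and
$|\alpha+4/g|\le Cr$.

\noindent{\rm(b)} For $V^\perp=|\x^\perp|^2$ and $a/r\to0$,
\[
\alpha=-\frac{r^2}a-\frac{\zeta(1/2)}{\sqrt2}\,r+o(r),
\quad\text{that is,}\quad
g_{\rm 1D}=g\Big(1+1.03\ldots\frac ar+o\Big(\frac ar\Big)\Big).
\]
{\rm(c)} For hard spheres, $\alpha>0$ if $a/r$ is sufficiently large.
\end{prop}

Take for $V$ a box, and let $N\to\infty$ at fixed linear density $\rho$.
Then $\mu\to\rho\min\{\rho,g\}$. Let $\rho^2e(g/\rho)$ denote the
Lieb-Liniger energy per particle. By Theorem~\ref{T1}, every limit point
of $\EQ/N-e^\perp/r^2$ equals
\[
\rho^2e(g_{\rm 1D}/\rho)\big(1+O(r^2\mu)\big)\quad(\alpha<0),
\qquad
\frac{\pi^2\rho^2}{3(1-\alpha\rho)^2}\big(1+O(r^2\mu)\big)
\quad(\alpha\ge0).
\]
Since $r^2\mu\le Ca\rho$, the error is smaller than the effect of the
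correction in (b) when $r\rho\ll1$. At fixed $a/r$ and low density, both
expressions become
\begin{equation}\label{ars}
\frac{\pi^2}3\rho^2\big(1+2\alpha\rho+O(r^2\rho^2)\big).
\end{equation}
This is the expansion of \cite{ARS}, now for a three-dimensional gas and
with either sign of $\alpha$.

\subsection{Power law traps}

Let $V(z)=L^{-2}|z/L|^s$ with $0<s\le\infty$; constants in this
subsection may depend on $s$. Let $E(N,L,g)$ be the minimum of
\[
\int_\R\Big(|\partial\sqrt\rho|^2+V\rho+\rho^3e(g/\rho)\Big)dz
\qquad\text{subject to}\quad\int\rho=N,
\]
and put $\bar\rho=N^{-1}\int\rho^2$ for the minimizer. Theorem~1.1 of
\cite{LSY} states that, for polynomially bounded $V^\perp$,
\begin{equation}\label{lsy}
\frac{\EQ-Ne^\perp/r^2}{E(N,L,g)}\to1
\end{equation}
if $N\to\infty$, $r/L\to0$, $a/r\to0$ and
$r^2\bar\rho\min\{\bar\rho,g\}\to0$.

\begin{thm}[Relative error]\label{T2}
We have $\mu\le C(L^{-2}+\bar\rho\min\{\bar\rho,g\})$. Under the
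hypotheses of Theorem~\ref{T1}, $cN\mu\le\EO(\alpha)\le CN\mu$, and hence
\begin{equation}\label{rel}
\left|\frac{\EQ-Ne^\perp/r^2}{\EO(\alpha)}-1\right|\le Cr^2\mu .
\end{equation}
Moreover, \eqref{lsy} remains true if the hypothesis $a/r\to0$ is
replaced by boundedness of $a/r$.
\end{thm}

Thus the relative error in \eqref{rel} is $O(r^2/L^2)$ in the ideal gas
and Gross-Pitaevskii regions (Regions 1 and 2 of \cite{LSY}). It is
$O(a\bar\rho)$ in the Thomas-Fermi region, and $O(r^2\bar\rho^2)$ in the
Lieb-Liniger and Girardeau-Tonks regions.

\begin{proof}
Put $\nu=l^{-2}+(N/l)\min\{N/l,g\}$, where $l\ge L$ is determined by
$V(l)=\nu$; for the box take $l=L$. The choice $I=[0,l]$ gives
$\mu\le2\nu$. The trial density $(2N/l)\sin^2(\pi z/l)$ on $I$, together
with $e(t)\le\min\{t/2,\pi^2/3\}$, gives $E(N,L,g)\le CN\nu$. So half of
the mass of the minimizer lies in $|z|\le Cl$, and $\bar\rho\ge cN/l$.
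This proves the first claim.

The bound $\EO(\alpha)\le CN\mu$ follows from Lemma~\ref{Ladd} below. For
the lower bound it suffices, by Proposition~\ref{Palpha}(a), to consider
a delta interaction of strength at least $cg$. Dropping the interaction
gives $\EO\ge cN/l^2$. Next, divide $[-l,l]$ into $\lfloor N/2\rfloor$
equal intervals with Neumann conditions. At least $N/2$ particles either
lie outside $[-l,l]$ or share an interval with another particle. The
former have potential energy at least $\nu$. By superadditivity and the
two-particle bound, the latter contribute at least
$c(N/l)\min\{N/l,g\}$ each. Hence $\EO\ge cN\nu$.

By \eqref{bare}, the last claim reduces to
$\EO(-4/g)/E(N,L,g)\to1$ as $N\to\infty$. This statement does not involve
$r$. We may therefore introduce an auxiliary harmonic trap of arbitrarily
small width, with the scattering length adjusted to give the same $g$.
For that system both \eqref{lsy} and \eqref{bare} apply.
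\end{proof}

\subsection{Optimality}\label{opt}

\begin{prop}\label{Popt}
Let $V(z)=z^2$, fix a small $r$, and determine $a$ by $Ng=1$, so that
$c\le\mu\le C$. Then, with $c>0$ independent of $r$,
\[
\limsup_{N\to\infty}\frac1N\Big(\EQ-\frac{Ne^\perp}{r^2}-\EO(\alpha)\Big)
\le-c\,r^2 .
\]
The same holds for any coupling constant $g'$ with $g'/g\to1$ in place of
$g_{\rm 1D}$.
\end{prop}

\begin{proof}
Let $\phi$ be the normalized minimizer of
$\int(|\phi'|^2+V\phi^2+\frac12\phi^4)$, with minimum $e_1$. By
\cite[Thm.~2.2]{LSY}, $\EQ/N-e^\perp/r^2\to e_1$ if $Ng=1$ and $r\to0$ as
$N\to\infty$. An auxiliary trap as in the preceding proof therefore shows
that $\EO(-4/g)/N\to e_1$. By concavity in the coupling constant, the
limit is the same for $g'$.

For fixed $r$, on the other hand, $\EQ/N$ converges \cite{LSY0} to the
minimum over normalized $\Phi$ of
\[
\int_{\R^3}\Big(|\nabla\Phi|^2+\big(r^{-2}V^\perp(\x^\perp/r)+V\big)\Phi^2
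+\frac{r^2}{2\|b\|_4^4}\Phi^4\Big).
\]
Take $\Phi=\phi(z)\,r^{-1}\tilde b(\x^\perp/r)$, where $\tilde b$ is the
normalization of $b-\kappa r^2\eta$ and $\eta=b^3-\|b\|_4^4\,b$. Since
$\eta\perp b$ and $\int b^3\eta=\|\eta\|_2^2>0$, its energy is at most
$e^\perp/r^2+e_1+C\kappa^2r^2-c\kappa r^2+Cr^4$. Choose $\kappa>0$ small.
\end{proof}

\section{Two-particle bounds}\label{two}

From now on we set $r=1$ by scaling and assume $V^\perp\ge0$, which is no
restriction. Then $a\le\Lambda$, and $g$ is a fixed multiple of $a$.
Constants $c,C>0$ depend only on $\Lambda$, $v$ and $V^\perp$. We put
\[
R=4R_0a,\qquad h^\perp=-\Delta^\perp+V^\perp-e^\perp .
\]
The operator $h^\perp\ge0$ has a spectral gap. Its ground state $b$ is
bounded, continuous and in $H^1$.

\subsection{The waveguide scattering length}

For a pair of particles write $z=z_1-z_2$, $Z=(z_1+z_2)/2$,
$B=b\otimes b$ and $h=h_1^\perp+h_2^\perp$. Let $u\ge0$ be a pair
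potential supported in $|z|<R$. On functions of
$(\x_1^\perp,\x_2^\perp,z)$ consider
\[
A=-2\partial_z^2+h+u,
\]
with quadratic form $\Q$. A function is called \emph{symmetric} if it is
invariant under exchange of the two particles. The zero mode
$\psi^0(z)=\langle B,\psi(z)\rangle$ of a symmetric function is even. Let
\[
\Pi=1-1_{\{|z|>R\}}|B\rangle\langle B| .
\]
Let $\D$ be the set of $\chi\in L^2$ of finite energy with $\chi^0(z)=0$
for $|z|\ge R$. The restriction of $\Q$ to $\D$ defines an operator
$A_{\rm D}$ on the range of $\Pi$. The Dirichlet condition for the zero
mode and the gap for the other modes give $A_{\rm D}\ge c$, even for
$u=0$. We define $\fg(u)$ and $\alpha(u)$ by
\begin{equation}\label{defalpha}
\fg(u)=\min_{\chi\in\D}\Q(B+\chi)=\frac4{R-\alpha(u)},
\end{equation}
and put $\alpha=\alpha(v_a)$.

The minimizer $\psi_*=B+\chi_*$ is unique and symmetric, and
$\Q(\chi,\psi_*)=0$ for all $\chi\in\D$. Integration by parts shows that
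$(\psi_*^0)'(R-)=\fg/4$. Hence
\begin{equation}\label{scatsol}
\psi_*+\tfrac14\fg\,(|z|-R)_+B
\end{equation}
solves $A\psi=0$ everywhere. It is a multiple of the solution
\eqref{asym}. Minimizing first over the zero mode outside the support of
$u$ shows that $\alpha(u)$ does not depend on the choice of $R$.

We say that $u$ is of \emph{type} $d\in\{1,3\}$ if it is a radial
function of $q\in\R^d$ supported in $|q|\le R/2$. Here $q=z$ for $d=1$
and $q=\x_1-\x_2$ for $d=3$. With $\B=\{|q|<R\}$ put
\[
\capa(u)=\min\Big\{\int_\B\big(2|\nabla\varphi|^2+u\varphi^2\big)dq\,:\
\varphi=1\text{ on }\partial\B\Big\}.
\]
For $d=1$ we have $\fg(u)=\capa(u)$. For $d=3$, the trial function
$B\varphi$ gives $\fg(u)\le C\capa(u)$, and
$\capa(u)=8\pi a_u/(1-a_u/R)$, where $a_u$ is the ordinary scattering
length of $u$. A potential of either type is called \emph{admissible} if
it is bounded and
\begin{equation}\label{adm}
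\capa(u)\le C_0a,\qquad\fg(u)\ge a/C_0,\qquad\alpha(u)\le R/3 .
\end{equation}
Here $C_0$ is a sufficiently large fixed constant. No estimate below
depends on $\|u\|_\infty$.

\subsection{Interpolation at fixed scattering length}

Our reference potential is $\gamma w$, where
$w(z)=R^{-1}1_{\{|z|\le R/2\}}$. An elementary calculation gives
$\alpha(\gamma w)=\frac R2(1-x^{-1}\coth x)$ with $x^2=\gamma R/8$. If
$\alpha(\gamma w)\le R/3$, then $x\le4$, and in this range
\begin{equation}\label{refpot}
c\gamma\le\fg(\gamma w)\le\gamma,\qquad
\alpha(\gamma w)=-4/\gamma+O(R).
\end{equation}
So for admissible $u$ there is a unique $\gamma_*$ with
$\alpha(\gamma_*w)=\alpha(u)$, and $ca\le\gamma_*\le Ca$.

Let $E_n(u)$ be the ground state energy of
\[
H_n(u)=\sum_{i=1}^n\big(-\partial_i^2+h_i^\perp+V(z_i)\big)
+\sum_{i<j}u(\x_i-\x_j),
\]
with $E_0=0$. For $u$ of type $1$ the variables separate, and $E_n(u)$ is
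the energy of a one-dimensional system. Until Subsection~\ref{concl} we
assume that $V$ is locally bounded and grows at most linearly. Of $\mu$
we use only that the expression in braces in \eqref{defmu} is at most
$2\mu$ for some $I$. The following result will imply Theorem~\ref{T1}.

\begin{thm}[Comparison at equal scattering length]\label{T3}
If $u$ is admissible and $\mu\le c$, then
$|E_N(u)-E_N(\gamma_*w)|\le CN\mu^2$.
\end{thm}

For bounded potentials $\chi_*=-A_{\rm D}^{-1}uB$. Therefore
$\fg((1-t)u+\gamma w)$ is smooth in $(t,\gamma)$, with partial
derivatives
\[
-\langle\psi_*,u\psi_*\rangle\le0
\qquad\text{and}\qquad
\langle\psi_*,w\psi_*\rangle>0 .
\]
The second inequality is strict, because if $\psi_*$ vanished for
$|z|\le R/2$ it would solve the free equation and equal $B$. For each
$t\in[0,1]$, the value $\fg(u)$ is attained at some
$\gamma\in[0,\gamma_*]$. The implicit function theorem thus gives a
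smooth nondecreasing function $\gamma(t)$, with $\gamma(0)=0$ and
$\gamma(1)=\gamma_*$, such that
\[
u_t=(1-t)u+\gamma(t)w\qquad\text{satisfies}\qquad\fg(u_t)=\fg(u).
\]
From now on $A$, $\Q$ and $\psi_*$ refer to $u_t$, and a dot denotes the
derivative in $t$. Then $|\dot u_t|\le u+\dot\gamma w$, and
\begin{equation}\label{cancel}
\langle\psi_*,\dot u_t\psi_*\rangle=0 .
\end{equation}

\subsection{Estimates inside the range of the potential}

When $u$ approximates a hard core, $\int u$ is large. We need bounds on
$\dot u_t$ that do not involve this integral. Let
$k_t=-2\Delta_q+(1-t)u$. Define functions on $\B$ by
\[
k_t\varphi_t=0,\quad\varphi_t|_{\partial\B}=1,\qquad
k_t\vartheta_t=1,\quad\vartheta_t|_{\partial\B}=0,
\]
and put
\[
\sigma_t=\dot\gamma(t)+\int_\B u\,\big(\varphi_t^2+a^{-2}\vartheta_t^2\big).
\]

\begin{lem}\label{Lloc}
We have $\int_0^1\sigma_t\,dt\le Ca$. If $F\ge0$ is bounded and
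$k_tF\le M$ in $\B$ for a constant $M\ge0$, then
\begin{equation}\label{loc}
\int uF^2\le C\sigma_t\big(\sup\nolimits_\B F^2+a^2M^2\big),\qquad
\int(1-t)uF\le Ca\big(\sup\nolimits_\B F+M\big).
\end{equation}
\end{lem}

\begin{proof}
First-order perturbation theory gives
\[
\int u\varphi_t^2=-\partial_t\capa((1-t)u),\qquad
\int u\vartheta_t^2=\partial_t\int\vartheta_t .
\]
Since $\int\vartheta_1\le CR^{d+2}\le Ca^3$, we obtain
$\int_0^1\sigma_t\,dt\le\gamma_*+\capa(u)+Ca\le Ca$. By the maximum
principle, $F\le\varphi_t\sup_\B F+M\vartheta_t$. This proves the first
inequality in \eqref{loc}. For the second, integrate the two equations
over $\B$. This gives $\int(1-t)u\varphi_t=\capa((1-t)u)\le Ca$ and
$\int(1-t)u\vartheta_t\le|\B|\le Ca$.
\end{proof}

Let $\|\psi(q)\|$ and $\|\psi(z)\|$ denote $L^2$ norms in all remaining
variables, and put
\[
[\psi]=\sup_{|q|<R}\|\psi(q)\|+\sup_{|z|<R}\|\psi(z)\| .
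\]
The part of $A$ that is not contained in $k_t$ is bounded below by
$-2e^\perp$. Kato's inequality therefore gives
\[
k_t\|\psi(q)\|\le C\|\psi(q)\|+\|(A\psi)(q)\| ,
\]
and the same holds for $-2\partial_z^2\|\psi(z)\|$. The local bound for
subsolutions with an $L^2$ source, valid in dimension at most three,
yields
\begin{equation}\label{sup}
[\psi]\le C\big(\|\psi\|_{L^2(|z|<R+1)}+\|A\psi\|_{L^2(|z|<R+1)}\big).
\end{equation}
Moreover, Lemma~\ref{Lloc} and $\int w=1$ give
\begin{equation}\label{udot}
\int|\dot u_t||\psi|^2\le C\sigma_t\big([\psi]^2+a^2[A\psi]^2\big).
\end{equation}

\subsection{The two-particle semigroup}

The next lemma turns the cancellation \eqref{cancel} into decay in time.
Put $\omega_\tau=\sqrt a+\tau^{-1/2}$ and
\[
\|\phi\|_\tau=\|e^{-|z|/\sqrt\tau}\phi\|_{L^2},\qquad
|\phi|_\tau=\tau^{-1/2}\|e^{-|z|/\sqrt\tau}\phi\|_{L^1}.
\]

\begin{lem}\label{Lsemi}
There is a constant $\tau_0$ such that the following holds for
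$\tau\ge\tau_0$ and symmetric $\phi\in L^2$. For $|z_0|\le\sqrt\tau$,
\begin{equation}\label{semi1}
\|e^{-\tau A}\phi\|_{L^2(|z-z_0|\le1)}
\le C\,\frac{1+a|z_0|}{1+a\sqrt\tau}\,\tau^{-1/4}\|\phi\|_\tau .
\end{equation}
Moreover, pointwise,
\begin{equation}\label{semi2}
\big|e^{-\tau A}\dot u_te^{-\tau A}\phi\big|
\le C\sigma_t\,\frac{\omega_\tau}{\tau(1+a\sqrt\tau)^2}\,
\frac{e^{-|z|/\sqrt\tau}}{\sqrt\tau}\,|\phi|_\tau .
\end{equation}
\end{lem}

\begin{proof}
Let $\tau\ge\tau_0/2$, with $\tau_0$ large, and normalize
$\|\phi\|_\tau=\tau^{1/4}$. Write $\theta=\tau^{-1/2}$,
$\nu=(1+a\sqrt\tau)^{-1}$ and $\psi_j=A^je^{-\tau A}\phi$. Below we use
only $j\le4$.

\emph{Step 1: Weighted bounds.} The form of
$e^{-\theta|z|}Ae^{\theta|z|}$ has real part $\Q-2\theta^2$. Its
imaginary part is bounded by $\Q+2\theta^2$. So its semigroup is bounded
by $e^{4\theta^2|\zeta|}$ for complex times with $|\arg\zeta|\le\pi/4$,
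and Cauchy's estimate gives
\begin{equation}\label{dav}
\|\psi_j\|_\tau\le C\tau^{1/4-j}.
\end{equation}
Since $A_{\rm D}\ge c$ and $\theta$ is small, the same formula for the
real part shows that $A_{\rm D}^{-1}$ is bounded in the norm
$\|\cdot\|_\tau$.

We also have $\|\chi_*\|^2+\|\partial_z\chi_*\|^2\le C\fg\le Ca$. For
$|z|>R$ the function $\chi_*$ decays exponentially, at a rate fixed by
the gap of $h$. As $\Pi\psi_*=1_{\{|z|\le R\}}B+\chi_*$, it follows that
\begin{equation}\label{star}
\|e^{\theta|z|}\Pi\psi_*\|\le C\sqrt a,\qquad[\psi_*]\le C .
\end{equation}
The second bound is \eqref{sup} applied to \eqref{scatsol}.

For $z>R$ the zero modes satisfy $-2(\psi_j^0)''=\psi_{j+1}^0$. The
Sobolev inequality on $[z,z+\sqrt\tau]$ and \eqref{dav} give
\begin{equation}\label{ode}
|\psi_j^0(z)|+\sqrt\tau\,|(\psi_j^0)'(z)|\le C\tau^{-j}e^{\theta z},
\qquad z\ge R .
\end{equation}

\emph{Step 2: Comparison with the scattering solution.} Put
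$p_j=\psi_j^0(R)$ and $\delta_j=\Pi(\psi_j-p_j\psi_*)$. By symmetry
$\delta_j\in\D$. Testing against elements of $\D$ shows that
$\delta_j=A_{\rm D}^{-1}\Pi\psi_{j+1}$. Hence
\begin{equation}\label{rec}
\|\delta_j\|_\tau\le C\|\Pi\psi_{j+1}\|_\tau,\qquad
\|\Pi\psi_j\|_\tau\le C\sqrt a\,|p_j|+C\|\Pi\psi_{j+1}\|_\tau .
\end{equation}
With \eqref{dav} and \eqref{ode} this gives
$\|\Pi\psi_j\|_\tau\le C\tau^{-j}$.

Let $\varkappa_j=(\delta_j^0)'(R-)$. Integration by parts gives
\[
\langle\Pi\psi_*,\psi_{j+1}\rangle=\Q(\psi_*,\delta_j)-4\varkappa_j
=-4\varkappa_j ,
\]
so $|\varkappa_j|\le C\|\Pi\psi_{j+1}\|_\tau$ by \eqref{star}. Since
$(\psi_j^0)'(R)=\varkappa_j+\fg p_j/4$ and $\fg\ge ca$, we obtain from
\eqref{ode} that $a|p_j|\le C\tau^{-j-1/2}$. Also $|p_j|\le C\tau^{-j}$.
Inserting these bounds in \eqref{rec} and using
$\tau^{-1/2}\le C\nu$, we find
\begin{equation}\label{coef}
|p_j|\le C\nu\tau^{-j},\qquad
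\|\Pi\psi_j\|_\tau\le C\nu\omega_\tau\tau^{-j}.
\end{equation}
For $R\le|z|\le\sqrt\tau+1$, \eqref{ode} now gives
$|\psi_0^0(z)|\le C(\nu+\theta|z|)\le C\nu(1+a|z|)$. Together with the
bound on $\Pi\psi_0$ this proves \eqref{semi1}.

\emph{Step 3: The cancellation.} The function
$\delta_j+\varkappa_j(|z|-R)_+B$ has a zero mode without kink at $\pm R$.
It is therefore mapped by $A$ to $\Pi\psi_{j+1}$. By \eqref{sup},
\eqref{rec} and \eqref{coef},
\[
[\delta_j]\le C\nu\omega_\tau\tau^{-j-1},\qquad
[\psi_1]\le|p_1|[\psi_*]+[\delta_1]\le C\nu/\tau .
\]
For $|z|<R$ we have $\psi_0=p_0\psi_*+\delta_0$, $A\psi_*=0$ and
$A\delta_0=\psi_1$. Since $a\le C\omega_\tau$, \eqref{udot} gives
\[
\int|\dot u_t||\psi_*|^2\le C\sigma_t,\qquad
\int|\dot u_t||\delta_0|^2\le C\sigma_t(\nu\omega_\tau/\tau)^2 .
\]
Decompose a second symmetric function $\phi'$ in the same way. The term
with two factors $\psi_*$ vanishes by \eqref{cancel}. Schwarz's
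inequality for the other three terms yields, without normalization,
\[
\big|\langle e^{-\tau A}\phi',\dot u_te^{-\tau A}\phi\rangle\big|
\le C\sigma_t\frac{\nu^2\omega_\tau}\tau\,
\tau^{-1/2}\|\phi'\|_\tau\|\phi\|_\tau .
\]
Apply this at time $\tau/2$ to $e^{-\tau A/2}\phi$ and
$e^{-\tau A/2}\phi'$. The kernel of $e^{-\tau A/2}$ is dominated by that
of $e^{\tau\partial_z^2}e^{-\tau h/2}$, and $e^{-\tau h/2}$ is uniformly
bounded from $L^1$ to $L^2$. Hence
$\tau^{-1/4}\|e^{-\tau A/2}\phi\|_{\tau/2}\le C|\phi|_\tau$. The function
on the left of \eqref{semi2} is symmetric, so \eqref{semi2} follows by
duality.
\end{proof}

\section{Bounds on the reduced densities}\label{dens}

We fix $t\in[0,1]$, assume that $\mu$ is sufficiently small, and
abbreviate $H_n=H_n(u_t)$ and $E_n=E_n(u_t)$. The ground state $\Psi$ of
$H_N$, taken without symmetry restriction, is unique and positive, hence
bosonic. We normalize it and write $\langle\cdot\rangle$ for its
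expectations. The relevant scales of length, time and density are
\begin{equation}\label{scales}
\ell=\mu^{-1/2},\qquad T=\ell^2\ge\tau_0,\qquad
\rho=\frac\mu a+\sqrt\mu=\frac{\mu(1+a\ell)}a .
\end{equation}

\subsection{Adding a particle}

\begin{lem}\label{Ladd}
$E_n-E_{n-1}\le C\mu$ for $1\le n\le N$.
\end{lem}

\begin{proof}
We use a nearest neighbor trial function as in \cite{dyson}. Let $I$ be
the interval associated with $\mu$, let $\rho_I=N/|I|$, and let $y$ be
the normalized Dirichlet ground state on $I$, so that $y^2\le2/|I|$. If
$\Psi'$ is the ground state of $H_{n-1}$, the form of $H_n-E_{n-1}$ on
$\Psi'\,b(\x_n^\perp)\,y(z_n)F$ equals
\[
\int\Psi'^2b^2\Big(|\nabla(yF)|^2
+\Big[V(z_n)+\sum_{j<n}u_t(\x_n-\x_j)\Big]y^2F^2\Big),
\]
where $\nabla$ acts on all variables. It suffices to find $0\le F\le1$
such that, for all $\x_1,\dots,\x_{n-1}$, the $\x_n$ integral above
(without $\Psi'^2$) is at most $C\mu$, while
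$\int b^2y^2F^2\,d\x_n\ge1/2$. The terms with $y'$ and $V$ are at most
$C\mu$.

If $\rho_I\ge g$, take $F=\min_{j<n}\varphi_0(q_{nj})$, with $\varphi_0$
extended by $1$ outside $\B$. The remaining terms are at most
$C\rho_I(\capa(u)+\gamma_*)\le C\mu$. The loss of norm is at most
$C\rho_IR^d\le C\mu$.

If $\rho_I<g$, then $\rho_I^2\le2\mu$. Take
$F=\min\{1,16\rho_I(\min_{j<n}|z_n-z_j|-R)_+\}$. The interaction term
vanishes, $|\nabla F|^2\le C\mu$, and the loss of norm is at most
$1/4+4R\rho_I\le1/2$.
\end{proof}

\subsection{Local particle numbers}

For $y\in\R$ put
\[
\cN_y=\sum_{i=1}^Ne^{-|z_i-y|/\ell},\qquad
m(y)=\big(\langle\cN_y\rangle/\ell\big)^{1/2}.
\]
Then
\begin{equation}\label{mprop}
\int m^2=2N,\qquad|m'|\le\frac m{2\ell}.
\end{equation}

\begin{lem}\label{Lnum}
For $k=2,3$ and all $y_1,\dots,y_k$,
\[
\langle\cN_{y_1}\cdots\cN_{y_k}\rangle\le C\ell^k\rho^{k-1}m(y_1)^2 .
\]
\end{lem}

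\begin{proof}
Fix a square $Q\subset\R^2$ of side $M=1+16R_0\Lambda\ge4R$. We claim
that for every small $\epsilon>0$ the tube $Q\times\R$ can be tiled by
congruent cells of length at most $\epsilon^{-1/2}$, with at most
$C(\epsilon/a+\sqrt\epsilon)$ cells per unit length, such that
\begin{equation}\label{cell}
\int_\Omega|F|^2\,d\x\le\frac C\epsilon\int_\Omega
\big(|\nabla F|^2+u_t(\x-\y)|F|^2\big)d\x
\end{equation}
for every cell $\Omega$ and every $\y\in\Omega$. Here $C$ is independent
of $\epsilon$.

The trial function $B\varphi_t$ gives
$ca\le\fg(u_t)\le C\capa((1-t)u)+\gamma(t)$. By \eqref{refpot}, $u_t$
therefore dominates a potential $u'$ of type $1$ or $3$ with
$\capa(u')\ge ca$. Let $l=\min\{a/\epsilon,\epsilon^{-1/2}\}$. Then
$l\ge2R$ and $l/a+l^2\le2/\epsilon$.

If $u'$ is of type $1$, take cells $Q\times J$ with $|J|=l$. On one side
of the longitudinal coordinate of $\y$, the interval $J$ contains a point
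$z'$ at distance $R$. For fixed $\x^\perp$, the definition of $\capa$
bounds $ca|F(z')|^2$ by the energy on $J$. Also
$\int_J|F|^2\le2l|F(z')|^2+2l^2\int_J|\partial_zF|^2$. This gives
\eqref{cell}.

If $u'$ is of type $3$, consider first a cube of side $s\ge4R$ containing
$\y$. It contains an octant of the ball of radius $s/2$ about $\y$. Along
each ray in this octant, Dyson's lemma \cite{dyson,LY} gives
\[
\int_0^\varrho\big(2|\partial_xF|^2+u'|F|^2\big)x^2dx\ge
ca|F(\varrho)|^2,\qquad s/4\le\varrho\le s/2 .
\]
The corresponding shell occupies a fixed fraction of the cube. By
Poincar\'e's inequality, \eqref{cell} thus holds on the cube with
constant $Cs^3/a$ in place of $C/\epsilon$. If $a/\epsilon<M^3$, we tile
by cubes with $s^3$ comparable to $a/\epsilon$; these have $s\ge4R$ for
small $\epsilon$. Otherwise $l\ge M$, and we take cells $Q\times J$ with
$|J|=l$. Such a cell contains a cube of side $M$ containing $\y$, and
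\[
\int_\Omega|F|^2\le Cl\int_{\rm cube}|F|^2
+Cl^2\int_\Omega|\partial_zF|^2 .
\]
This proves the claim.

Let $e_1=-\partial_1^2+h_1^\perp+\sum_{j>1}u_t(\x_1-\x_j)$. Let
$\chi_i$ be the indicator of the event that $\x_i$ lies in a cell
containing no other particle. The gap of $h^\perp$ implies
$1\le C(h^\perp+1_Q)$. Since $b$ is bounded above and below on $Q$, we
can apply \eqref{cell} to the wave function divided by $b(\x_1^\perp)$.
We obtain
\begin{equation}\label{lonely}
1\le C\epsilon^{-1}e_1+C\chi_1 .
\end{equation}

Now let $\mathcal F$ be $\cN_{y_1}$ or $\cN_{y_1}\cN_{y_2}$, and put
$\Phi=(e^{-|z_1-y|/\ell}\mathcal F)^{1/2}\Psi$. The logarithm of the
prefactor has gradient at most $C/\ell$. Hence
$\langle\Phi,(H_N-E_N)\Phi\rangle\le C\mu\|\Phi\|^2$. Since
$H_N\ge e_1+E_{N-1}$, Lemma~\ref{Ladd} gives
$\langle\Phi,e_1\Phi\rangle\le C\mu\|\Phi\|^2$. Choose $\epsilon$ to be a
large constant times $\mu$. Then \eqref{lonely} yields
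$\|\Phi\|^2\le C\langle\Phi,\chi_1\Phi\rangle$.

Finally we sum over the choice of the distinguished particle. Each cell
contains at most one particle with $\chi_i=1$, so
$\sum_i\chi_ie^{-|z_i-y|/\ell}\le C\rho\ell$. Therefore
$\langle\cN_y\mathcal F\rangle\le C\rho\ell\langle\mathcal F\rangle$,
and the lemma follows.
\end{proof}

\subsection{Pointwise bounds}

For an $N$-particle function $\Phi$ and $k=2,3$ define a function of
$\x_1,\dots,\x_k$ by
\[
\|\Phi\|_{(k)}=\Big(\frac{N!}{(N-k)!}\int|\Phi|^2\,d\x_{k+1}\cdots
d\x_N\Big)^{1/2},\qquad f_k=\|\Psi\|_{(k)} .
\]
If $N=2$, all terms with $k=3$ are absent. Let $H'$ be obtained from
$H_k$ by omitting any part of $V$ or of the interactions. By the
Feynman-Kac formula, the kernel of $e^{-sH_N}$ is dominated by that of
$e^{-sH'}\otimes e^{-sH_{N-k}}$. Minkowski's inequality and
Lemma~\ref{Ladd} give the subsolution property (cf.\ \cite{HO})
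\begin{equation}\label{sub}
f_k\le e^{C\mu s}e^{-sH'}f_k,\qquad s\ge0 .
\end{equation}
Two choices of $H'$ are
\[
H^{(2)}=A-\tfrac12\partial_Z^2,\qquad
H^{(3)}=H^{(2)}-\partial_3^2+h_3^\perp .
\]
We also put
\[
\beta(\x^\perp)=e^{-|\x^\perp|},\qquad
W(z)=\frac{1+a\min\{|z|,\ell\}}{1+a\ell}.
\]

\begin{lem}\label{Lpt}
For $k=2,3$,
\begin{equation}\label{pt}
f_k\le C\M_k,\qquad
\M_k=\rho^{(k-1)/2}\,m(z_1)\,W(z_1-z_2)\prod_{i=1}^k\beta(\x_i^\perp).
\end{equation}
\end{lem}

\begin{proof}
Let $\|f_k(\z)\|$ denote the transverse $L^2$ norm at fixed
$\z=(z_1,\dots,z_k)$. Use \eqref{sub} at $s=T$, with $V$ and all
interactions omitted. Bounding the Gaussians by exponentials and applying
Lemma~\ref{Lnum}, we get
\begin{equation}\label{crude}
\|f_k(\z)\|^2\le C\ell^{-k}\langle\cN_{z_1}\cdots\cN_{z_k}\rangle
\le C\rho^{k-1}m(z_1)^2 .
\end{equation}
Now use \eqref{sub} at $s=T$ with $H'=H^{(k)}$. Apply \eqref{semi1} in
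the relative variables of the pair $(1,2)$, bounding the right side by
\eqref{crude}. In view of \eqref{mprop}, the heat flow in $Z$ changes $m$
by at most a constant factor. The result is
\begin{equation}\label{slab}
\int_{|\z'-\z|\le1/2}\|f_k(\z')\|^2d\z'
\le C\rho^{k-1}m(z_1)^2W(z_1-z_2)^2
\end{equation}
for $|z_1-z_2|\le\ell$. For $|z_1-z_2|>\ell$ this is already contained in
\eqref{crude}.

The transverse decay follows by Agmon's argument. Differentiating
\eqref{sub} at $s=0$ gives
$(-\Delta+\sum_iV^\perp(\x_i^\perp)-C)f_k\le0$ weakly. The logarithm of
the right side of \eqref{slab} has a Lipschitz constant
$2\lambda_0\le C$. Test the inequality with $G^2f_k$, where
\[
G=\exp\Big(\min\Big\{\sum_i|\x_i^\perp|,n\Big\}
-(\lambda_0+1)|\z'-\z|\Big).
\]
Outside a bounded set of transverse variables, independent of $n$, we
have $\sum_iV^\perp-C\ge|\nabla\log G|^2+1$. Hence $\int G^2f_k^2$ is
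bounded by a constant times its contribution from that set. By
\eqref{slab} this is at most $C\rho^{k-1}m(z_1)^2W(z_1-z_2)^2$. Let
$n\to\infty$ and apply the local bound for subsolutions of $-\Delta-C$.
\end{proof}

We need a refinement inside the range of $u$. Fix a constant
$\lambda\ge1$ exceeding the Lipschitz constants of $\log\M_k$, in the
coordinates formed by $q$ and the remaining center of mass and
one-particle variables. Put $\kappa=2\lambda^2+1$ and
\[
\xi_t=(k_t+\kappa)^{-1}e^{\lambda|q|}\qquad\text{on }\R^d .
\]
Then $0\le\xi_t\le Ce^{\lambda|q|}$ and $k_t\xi_t\le C$ in $\B$. By
Lemma~\ref{Lloc},
\begin{equation}\label{xi}
\int u\xi_t^2\le C\sigma_t,\qquad\int(1-t)u\xi_t\le Ca .
\end{equation}
For $0\le\tau\le\tau_0$, averaging \eqref{sub} over $s\in[0,1]$ gives
\[
e^{-\tau H^{(k)}}f_k\le C\int_0^{\tau_0+1}e^{-sH^{(k)}}\M_k\,ds .
\]
For bounded times, $e^{-sH^{(k)}}$ is dominated by a constant times the
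product of $e^{-sk_t}$ and the free heat kernel in the other variables.
The free heat flow changes a function with Lipschitz logarithm by at most
a constant factor. Hence, for $0\le\tau\le\tau_0$,
\begin{equation}\label{core}
e^{-\tau H^{(k)}}f_k\le C\M_k\ \ \text{everywhere},\qquad
e^{-\tau H^{(k)}}f_k\le C\M_k\,\xi_t(q)\ \ \text{for }|q|\le R .
\end{equation}
Note also that $W(z)\le C/(1+a\ell)$ for $|z|\le R$.

\begin{lem}\label{Lsource}
Let $j\ge0$ be an integrable function of $\x_1-\x_2\in\R^3$ or of
$z_1-z_2\in\R$, with integral $J$. Then
\begin{align}
\int j\,m(z_1)\,f_2&\le C\sqrt\rho\,NJ,\label{s1}\\
\int j\,m(z_1)\,V(z_1)\,f_2&\le C\mu\sqrt\rho\,NJ,\label{s2}\\
\int j\,m(z_1)\,u_t(\x_1-\x_3)\,f_3&\le C\mu\,NJ.\label{s3}
\end{align}
\end{lem}

\begin{proof}
For both kinds of $j$ we have $\int j\,\beta(\x_2^\perp)\,d\x_2\le CJ$.
Thus \eqref{s1} follows from \eqref{pt} and \eqref{mprop}.

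Since $f_3$ is symmetric, we may apply \eqref{core} with $\tau=0$ to the
pair $(1,3)$. With \eqref{xi} and $\gamma(t)\le Ca$ this gives
\[
\int u_t(\x_1-\x_3)f_3\,d\x_3\le\frac{Ca\rho}{1+a\ell}\,
m(z_1)\beta(\x_1^\perp)\beta(\x_2^\perp).
\]
The prefactor is $C\mu$ by \eqref{scales}, which proves \eqref{s3}.

For \eqref{s2}, note that $e^{-sh^\perp}\beta\le C\beta$ uniformly in
$s\ge0$. Indeed, the left side is uniformly bounded, because
$e^{-sh^\perp}$ is an $L^2$ contraction and $e^{-h^\perp}$ maps $L^2$ to
$L^\infty$. Outside a large disc $h^\perp\beta\ge0$, and the maximum
principle applies there. Now use \eqref{sub}, keeping $V(z_1)$ but
omitting $V(z_2)$ and the interaction. Average over $s\in[0,T]$ and
insert \eqref{pt} with $W\le1$. This gives
\[
f_2\le C\sqrt\rho\,\mu\,F(z_1)\beta(\x_1^\perp)\beta(\x_2^\perp),\qquad
F=(-\partial^2+V+\mu)^{-1}m\ge0 .
\]
We have $\|F'\|_2\le\ell\|m\|_2$ and $\|m'\|_2\le\|m\|_2/\ell$. Testing
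the equation for $F$ with $m$ yields
$\int VFm\le\|m\|_2^2+\|F'\|_2\|m'\|_2\le CN$, and \eqref{s2} follows.
\end{proof}

\section{Proof of Theorem~\ref{T1}}\label{proof}

\subsection{The derivative of the energy}

We first prove Theorem~\ref{T3}. The ground state is nondegenerate and
$\dot u_t$ is bounded, so
\[
\dot E_N=\binom N2\langle\Psi,\dot u_t\Psi\rangle ,
\]
where $\dot u_t$ acts on the pair $(1,2)$. Separate this pair from the
trap and from the other particles by writing $H_N-E_N=K+S$, with
\begin{align*}
K&=H^{(2)}+H_{N-2}-E_N,\\
S&=V(z_1)+V(z_2)+\sum_{i\ge3}\big(u_t(\x_1-\x_i)+u_t(\x_2-\x_i)\big)\ge0 .
\end{align*}
Since $\Psi$ decays exponentially and $V$ grows at most linearly,
$S\Psi\in L^2$. Moreover $K\Psi=-S\Psi$. Put
$\Xi_\tau=e^{-\tau K}\dot u_te^{-\tau K}\Psi$. Differentiating
$\langle\Psi,\Xi_\tau\rangle$ in $\tau$ gives the identity
\begin{equation}\label{duh}
\langle\Psi,\dot u_t\Psi\rangle=\langle\Psi,\Xi_T\rangle
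-2\int_0^T\langle S\Psi,\Xi_\tau\rangle\,d\tau .
\end{equation}
The function $\Xi_\tau$ is symmetric in particles $1,2$ and in particles
$3,\dots,N$. By Schwarz's inequality in the remaining variables,
\begin{align}
|\dot E_N|\le{}&\frac12\int f_2\,\|\Xi_T\|_{(2)}\nonumber\\
&+2\int_0^T\!d\tau\left(\int V(z_1)f_2\,\|\Xi_\tau\|_{(2)}
+\int u_t(\x_1-\x_3)f_3\,\|\Xi_\tau\|_{(3)}\right).\label{three}
\end{align}
As in \eqref{sub}, for $\tau\le T$ and any $\Phi$ we have
\begin{equation}\label{dom}
\|e^{-\tau K}\Phi\|_{(k)}\le Ce^{-\tau H^{(k)}}\|\Phi\|_{(k)} .
\end{equation}
Abbreviate $\Gamma_k=\rho^{(k-1)/2}/(1+a\ell)$.

\medskip\noindent\emph{Short times, $\tau\le\tau_0$.}
By \eqref{dom},
\[
\|\Xi_\tau\|_{(k)}\le Ce^{-\tau H^{(k)}}(u+\dot\gamma w)\,
e^{-\tau H^{(k)}}f_k ,
\]
and by \eqref{core},
\[
(u+\dot\gamma w)\,e^{-\tau H^{(k)}}f_k
\le C\Gamma_k\,m(Z)\,\big(u\xi_t(q)+\dot\gamma w(z)\big).
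\]
Dominate the remaining semigroup as in the proof of \eqref{core}, using
$e^{-\tau k_t}$ for the first term and the free kernel for the second.
Integrate over $\tau$ and use $m(Z)\le m(z_1)e^{|z|/4\ell}$. We obtain
\begin{equation}\label{short}
\int_0^{\tau_0}\|\Xi_\tau\|_{(k)}\,d\tau
\le C\Gamma_k\,m(z_1)\big(j^{\rm I}(q)+j^{\rm II}(z)\big),
\end{equation}
where
\[
j^{\rm I}=e^{\lambda|q|}(k_t+\kappa)^{-1}(u\xi_t),\qquad
j^{\rm II}=\dot\gamma\,e^{\lambda|z|}(-2\partial_z^2+\kappa)^{-1}w .
\]
By symmetry of the resolvent and \eqref{xi},
$\int j^{\rm I}=\int u\xi_t^2\le C\sigma_t$. Also
$\int j^{\rm II}\le C\dot\gamma\le C\sigma_t$.

\medskip\noindent\emph{Long times, $\tau_0\le\tau\le T$.}
The operator $K-A$ acts only on $Z,\x_3,\dots,\x_N$, so
\[
\Xi_\tau=e^{-2\tau(K-A)}\,e^{-\tau A}\dot u_te^{-\tau A}\Psi .
\]
Apply \eqref{semi2} at fixed values of these variables. By Minkowski's
inequality, the norm $\|\cdot\|_{(k)}$ of $|\Psi|_\tau$ is at most
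$|f_k|_\tau$. From \eqref{pt} and \eqref{mprop},
\[
|f_k|_\tau\le C\Gamma_k\,(1+a\sqrt\tau)\,m(Z),
\]
with an additional factor $\beta(\x_3^\perp)$ if $k=3$. We estimate
$e^{-2\tau(K-A)}$ as in \eqref{dom}, using
$e^{\tau\partial_Z^2}m\le Cm$ and $e^{-2\tau h^\perp}\beta\le C$. This
gives
\begin{equation}\label{long}
\|\Xi_\tau\|_{(k)}\le C\Gamma_k\,m(z_1)\,j_\tau(z),\qquad
j_\tau(z)=\frac{\sigma_t\,\omega_\tau}{\tau(1+a\sqrt\tau)}\,
\frac{e^{-|z|/2\sqrt\tau}}{\sqrt\tau}.
\end{equation}
We have $\int j_T\le C\sigma_t\mu$. Moreover,
$\int_{\tau_0}^Td\tau\int j_\tau\le C\sigma_t$, because
\[
\int_{\tau_0}^\infty\frac{\sqrt a+\tau^{-1/2}}{\tau(1+a\sqrt\tau)}\,d\tau
\le C+C\sqrt a\,\ln(2+1/a)\le C .
\]

Now insert \eqref{short} and \eqref{long} in \eqref{three} and apply
Lemma~\ref{Lsource}. In view of \eqref{scales},
\[
|\dot E_N|\le C\sigma_tN\mu\,\big(\Gamma_2\sqrt\rho+\Gamma_3\big)
\le C\sigma_tN\frac{\mu\rho}{1+a\ell}=C\,\frac{\sigma_t}a\,N\mu^2 .
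\]
Since $\int_0^1\sigma_t\,dt\le Ca$, Theorem~\ref{T3} follows. \qed

\subsection{Conclusion}\label{concl}

Consider the bounded potentials $\min\{v_a,n\}$. Their capacities are at
most $16\pi a$, and their waveguide scattering lengths converge to
$\alpha$. By Proposition~\ref{Palpha}(a) they are admissible for large
$n$. Their ground state energies converge to $\EQ-Ne^\perp$, by monotone
convergence of forms and compactness.

Likewise, the one-dimensional interaction is approximated by the
potentials
\[
\tfrac n2\,g_{\rm 1D}\,1_{\{|z|\le1/n\}}\quad(\alpha<0),\qquad
n^2\,1_{\{|z|\le\alpha+1/n\}}\quad(\alpha\ge0).
\]
Their scattering lengths converge to $\alpha$, so they too are admissible
for large $n$. Their ground state energies converge to $\EO(\alpha)$.

Let $\gamma$ be determined by $\alpha(\gamma w)=\alpha$. The energy
$E_N(\gamma w)$ is continuous in $\gamma$. Theorem~\ref{T3}, applied to
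both sequences, therefore shows that $\EQ-Ne^\perp$ and $\EO(\alpha)$ are
both within $CN\mu^2$ of $E_N(\gamma w)$. This is \eqref{main}.

In the same way, $\EO(-4/g)$ is within $CN\mu^2$ of $E_N(\gamma'w)$,
where $\alpha(\gamma'w)=-4/g$. Both $\gamma$ and $\gamma'$ are comparable
to $a$. By \eqref{refpot} and Proposition~\ref{Palpha}(a) we have
$|1/\gamma-1/\gamma'|\le C$, hence $|\gamma-\gamma'|\le Ca^2$. For
$\gamma''$ between them, $\gamma''w$ is admissible, and \eqref{pt} gives
\[
0\le\partial_{\gamma''}E_N(\gamma''w)=\frac12\int wf_2^2
\le\frac{C\rho N}{(1+a\ell)^2}.
\]
Consequently
\[
|E_N(\gamma w)-E_N(\gamma'w)|\le CN\mu\,\frac a{1+a\ell}
\le CN\mu\min\{a,\sqrt\mu\},
\]
which proves \eqref{bare}.

Finally, a general $V$ is the increasing limit of the potentials
$\min\{V,n(1+|z|)\}$. Our estimates hold for each of them with the same
$\mu$ and the same constants, and the energies converge. This completes
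the proof of Theorem~\ref{T1}. \qed

\medskip\noindent\emph{Remark.} Theorem~\ref{T3} also compares two
potentials of type $1$. For a one-dimensional gas with a fixed nonzero
repulsive potential of finite range, it gives the expansion \eqref{ars}
with relative error $O(\rho^2)$. The error obtained in \cite{ARS} for
such potentials is $O(\rho^{6/5})$.

\appendix
\section{Appendix: Proof of Proposition~\ref{Palpha}}

We keep $r=1$. In (a) and (b) we may assume that $v$ is bounded, since
the estimates are uniform under truncation. Let $\varphi$ solve
$(-2\Delta+v_a)\varphi=0$ on $\R^3$ with $\varphi\to1$ at infinity. We
use the standard facts
\[
0\le1-\varphi\le\frac a{|\x|},\qquad|\nabla\varphi|\le\frac a{|\x|^2},
\qquad
\int v_a\varphi=\int\big(2|\nabla\varphi|^2+v_a\varphi^2\big)=8\pi a .
\]
Below, $\x=\x_1-\x_2$.

\begin{proof}[Proof of (a)]
The trial function $B\min\{1,(|z|-R_0a)_+/(R-R_0a)\}$ in
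\eqref{defalpha} gives $\alpha\le R_0a$.

Next put $u'=\min\{v_a,a^{-2}\}$. Then $u'\le R_0^2/|\x|^2$ and
$\int u'B^2\ge ca$. By Hardy's inequality and $A_{\rm D}\ge c$,
\[
ca\le2\int u'\psi_*^2+2\int u'\chi_*^2\le C\fg(v_a).
\]
So $\alpha\ge-C/a$, which proves (a) when $a$ is bounded away from zero.

For small $a$ use \eqref{defalpha} with $R$ replaced by $1$. Let
$F=1-\eta(1-\varphi)$, where $\eta$ is a smooth radial cutoff, equal to
$1$ for $|\x|\le1/2$ and to $0$ for $|\x|\ge1$. Since $b^2\in H^1$,
\[
\int b(\y^\perp)^2\,b(\y^\perp+\x^\perp)^2\,d\y^\perp
=\|b\|_4^4+O(|\x^\perp|^2),
\]
and therefore
\[
\Q(BF)=\int B^2\big(2|\nabla F|^2+v_aF^2\big)=g+O(a^2).
\]
For $\chi\in\D$, integration by parts gives
\[
|\Q(\chi,BF)|\le Ca\int_{|\x|\le1}|\chi|
\Big(B+\frac{|\nabla B|}{|\x|^2}\Big)\le Ca\,\Q(\chi)^{1/2}.
\]
The last step uses Hardy's inequality for $\chi$ and the fact that
$|\nabla B|/|\x|$ is square integrable on $|\x|\le1$. Minimizing
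$\Q(BF+\chi)$ over $\chi$, we find $4/(1-\alpha)=g+O(a^2)$. Hence
$\alpha=-4/g+O(1)$.
\end{proof}

\begin{proof}[Proof of (b)]
The transverse center of mass separates. The free relative operator is
$-2\Delta+\frac12|\x^\perp|^2-2$, with transverse ground state
$\phi_0=e^{-|\x^\perp|^2/4}$ and $\int\phi_0^2=2\pi$. Let $p_s$ be its
heat kernel and put
\[
G(\x,\y)=\int_0^\infty\Big(p_s(\x,\y)
-\frac{\phi_0(\x^\perp)\phi_0(\y^\perp)}{2\pi\sqrt{8\pi s}}\Big)ds .
\]
This is the Green function whose zero mode part is $-|z-z'|/4$. Mehler's
formula and dominated convergence give, as $\x,\y\to0$,
\[
G(\x,\y)-\frac1{8\pi|\x-\y|}\to G_0=\int_0^\infty
\Big(\frac1{e^{4s}-1}-\frac1{4s}\Big)\frac{ds}{2\pi\sqrt{8\pi s}}
=\frac{\zeta(1/2)}{8\sqrt2\,\pi}.
\]

The minimizer $\psi_*$ is nonnegative. Indeed, taking the absolute value
preserves the energy and does not decrease the zero mode at $\pm R$. By
(a), $\alpha<0$ for small $a$. Normalize the scattering solution $\psi$
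so that its zero mode is $(1-|z|/\alpha)\phi_0$ for large $|z|$, and let
$\varrho=v_a\psi\ge0$. Then
\[
\psi=\phi_0-G\varrho,\qquad-\frac1\alpha=\frac1{8\pi}\int\varrho\,\phi_0 .
\]
Integrate the first equation against $v_a\varphi$, and use
$(8\pi|\x|)^{-1}*(v_a\varphi)=1-\varphi$. The terms containing
$\int\varrho\varphi$ cancel, leaving
\[
\int\varrho=8\pi a\Big(1+O(a^2)-\big(G_0+o(1)\big)\int\varrho\Big).
\]
Since $\phi_0=1+O(a^2)$ on the support of $\varrho$, we conclude that
$\alpha=-1/a-8\pi G_0+o(1)$. Finally, $g=4a$ for this trap.
\end{proof}

\begin{proof}[Proof of (c)]
For $|z|\le a/2$, the function $\psi_*$ vanishes on the set
$|\x_1^\perp-\x_2^\perp|\le a/2$. For large $a$ this set carries at least
half of the mass of $B^2$. The gap of $h$ then implies
$\langle\psi_*(z),h\psi_*(z)\rangle\ge c\|\psi_*(z)\|^2$, with $c$
independent of $a$. Hence $\Q(\psi_*)$ is at least the one-dimensional
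energy of $\|\psi_*(z)\|$ in the potential $c\,1_{\{|z|\le a/2\}}$. Since
$\|\psi_*(\pm R)\|\ge1$, this gives $\alpha\ge a/2-C$, with $C$
independent of $a$.
\end{proof}

\end{document}
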